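\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\frakB}{\mathfrak{B}}
\newcommand{\frakJ}{\mathfrak{J}}
\newcommand{\frakM}{\mathfrak{M}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Prob}{Prob}

\newtheorem*{coro}{Corollary}
\newtheorem*{lemm}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{theo}{Theorem}
\newtheorem*{maintheo}{Main Theorem}
\numberwithin{equation}{subsection}

\title[Forms in many matrix variables]{On the integral zeros of forms in many matrix variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for systems of noncommutative forms of large strength evaluated on $n \times n$ integer matrices. The required strength does not depend on $n$. In particular, the asymptotic formula in Waring's problem for integer matrices holds with a number of summands depending only on the exponent.
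\end{abstract}

\maketitle

We fix integers $d \geq 2$ and $r \geq 1$, and put $[k] = \{1, \ldots, k\}$ and $e(x) = \exp(2 \pi i x)$. The maximum norm is $|\cdot|$, and $\|\cdot\|$ is the distance to the nearest integral vector. The letter $P$ stands for a large real parameter. An estimate containing $\eps$ is asserted for every $\eps > 0$. Implied constants may depend on $\eps$ and on all fixed data, including the forms and the size of the matrices.

\section*{Introduction and the main result}

Birch~\cite{Bir62} counted asymptotically the integral solutions of a sufficiently non-singular system of forms in many variables. Suppose that $\bbZ$ is replaced by a larger ring of finite rank. Then each equation turns into many equations over $\bbZ$, and one asks whether the number of unknowns has to grow with the ring. For number fields this question goes back to Siegel's work~\cite{Sie} on Waring's problem. Bounds independent of the field were found by Birch~\cite{Bir61} for sums of powers and by Skinner~\cite{Ski} for general systems. We solve the corresponding problem for the matrix rings $M_n(\bbZ)$. As far as we know, it was open even for sums of squares.

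Equations over noncommutative orders were recently taken up by Arala, Getz, Hou, Hsu, Li and Wang~\cite{AGHHLW}, who counted the zeros of $x_1^2 \pm \cdots \pm x_m^2$ in integral quaternions for $m \geq 9$. For matrices of arbitrary size one can apply the general theorems on systems of forms. However, an equation $f(X) = A$ in $m$ unknown matrices consists of $n^2$ scalar equations, and each entry of $f(X)$ is a sum of only $mn$ products of forms of lower degree. The criteria of Birch and of Schmidt~\cite{Sch} are quadratic in the number of equations, so they need $m \gg n^3$. The linear criteria of Rydin Myerson~\cite{Mye18, Mye19} for quadratic and cubic systems still need $m \gg n$.

By a \emph{noncommutative form} we mean a homogeneous element of the free algebra $\bbQ\langle x_1, \ldots, x_m \rangle$. The \emph{strength} of a form of degree $d$ is the least number of forms of degrees between $1$ and $d - 1$ which generate a two-sided ideal containing it. The strength of a system $f = (f_1, \ldots, f_r)$ of forms of degree $d$ is the least strength of a non-trivial rational linear combination of its members. This is an analogue of Schmidt's $h$-invariant.

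Commutators have trace zero, and this may restrict the values of $f$. Let $\calC$ be the space of $c \in \bbQ^r$ such that $\sum c_l f_l$ is a sum of commutators. For $A \in M_n(\bbZ)^r$ put $\tr A = (\tr A_1, \ldots, \tr A_r)$. If $f$ has integral coefficients, then it maps $M_n(\bbZ)^m$ to the lattice
\[
\Lambda = \{ A \in M_n(\bbZ)^r \mid \tr A \in \calC^\perp \}
\quad \text{of rank} \quad R = r n^2 - \dim \calC .
\]
A solution of $f(X) = A$ is called \emph{non-singular} if the differential of $f$ at $X$ has rank $R$. After choosing a basis of $\Lambda$ we have the usual singular series $\frakS$ and singular integral $\frakJ$ (see~\ref{circle}).

\begin{maintheo}
There exist $\sigma$ and $n_0$, depending only on $d$ and $r$, with the following property. Let $f$ be a system of $r$ integral noncommutative forms of degree $d$ in $m$ variables, of strength greater than $\sigma$. Let $n \geq n_0$ and let $\frakB \subset M_n(\bbR)^m$ be a box. Then for some $\delta > 0$, uniformly in $A \in \Lambda$,
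\begin{multline*}
\# \{ X \in M_n(\bbZ)^m \cap P \frakB \mid f(X) = A \} \\
= \frakS(A) \, \frakJ(P^{-d} A) \, P^{m n^2 - d R} + O(P^{m n^2 - d R - \delta}).
\end{multline*}
The singular series and the singular integral converge absolutely. We have $\frakS(A) > 0$ if $f(X) = A$ has a non-singular solution over every $\bbZ_p$, and $\frakJ(B) > 0$ if $f(X) = B$ has a non-singular solution in the interior of $\frakB$.
\end{maintheo}

If a single form becomes non-singular when its variables are made to commute, then its strength is at least $m/2$. For such forms we obtain the formula for \emph{all} $n \geq 1$, as soon as $m$ exceeds a bound depending only on $d$. This covers Waring's problem. We also deduce that, under the assumptions of Main Theorem, the scheme of $n$-dimensional modules over the algebra with relations $f_1, \ldots, f_r$ is an irreducible complete intersection with rational singularities.

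Two-sided ideals cannot be replaced by sums of products in the definition of strength. Indeed, $\sum_{i \in [k]} x_i y z_i$ is not a sum of fewer than $k$ products of forms of lower degree. Yet its solutions with $y = 0$ already exceed the expected order of magnitude. Our value of $\sigma$ is very large in general. Moreover, the proof uses nilpotent matrices, so it says nothing about orders in division algebras.

Section~\ref{sect_sums} reduces the asymptotic formula to a mean value estimate, and Section~\ref{sect_forms} gives a regularization lemma over $\bbQ$. The estimate is proved in Section~\ref{sect_proof}. There we restrict $f$ to block matrices on which it becomes a sum of many independent matrix products. We show that a number of such restrictions bounded independently of $n$ controls all traceless matrices, and we count the solutions of product equations by sorting them according to rank. Section~\ref{sect_appl} contains the applications.

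\section{Preliminaries on multilinear maps and exponential sums}
\label{sect_sums}

This section follows the classical pattern of Hua~\cite{Hua}: a mean value estimate of the right order, combined with an arbitrarily small saving on the minor arcs, gives an asymptotic formula.

\subsection{} \label{density}
A \emph{multilinear map} is a $d$-linear map $H$ defined on a product $\bbZ^{N_1} \times \cdots \times \bbZ^{N_d}$. We write $H' \leq H$, and call $H'$ a \emph{restriction} of $H$, if
\[
H'(y^1, \ldots, y^d) = H(\varphi_1 y^1, \ldots, \varphi_d y^d)
\]
for some $\bbZ$-linear maps $\varphi_j$. The direct sum of two maps with the same target is $(H \oplus H')(y, y') = H(y) + H'(y')$. Unless stated otherwise, $\Prob$ refers to arguments whose coordinates are independent and uniformly distributed in $\bbZ \cap [-P, P]$. For a real-valued multilinear map $T$ put
\[
\rho(T) = \Prob \bigl( \| T(y^1, \ldots, y^{d-1}, e_i) \| \leq P^{-1} \text{ for all } i \in [N_d] \bigr),
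\]
where the $e_i$ are the standard basis vectors.

\begin{lemm}
Let $H$ and $H'$ be multilinear maps with values in $\bbZ^R$, and let $\alpha \in \bbR^R$.
\begin{enumerate}
\item $\rho(\alpha \cdot (H \oplus H')) = \rho(\alpha \cdot H) \, \rho(\alpha \cdot H')$.
\item If $H' \leq H$, then $\rho(\alpha \cdot H) \ll \rho(\alpha \cdot H')$ uniformly in $\alpha$.
\item $\int_{[0,1]^R} \rho(\alpha \cdot H) \, d\alpha \ll \Prob(H = 0)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Point (1) is clear.

(2) For a homomorphism $h \colon \bbZ^N \to (\bbR/\bbZ)^M$ let $B_h(P, \delta)$ be the set of $y$ with $|y| \leq P$ and $\|h(y)\| \leq \delta$. For fixed $c$ we have, uniformly in $h$ and $\delta$,
\begin{equation} \label{doubling}
\# B_h(cP, c\delta) \ll \# B_h(P, \delta).
\end{equation}
Indeed, the former set splits into $O(1)$ pieces such that the difference of two elements of one piece lies in the latter.

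Let $\varphi \colon \bbZ^{N'} \to \bbZ^N$ be linear. Count the pairs $(x, z)$ with $|z| \leq P$ and $x + \varphi z \in B_h(P, \delta)$. Each $z$ occurs in $\# B_h(P, \delta)$ pairs. Only $O(P^N)$ vectors $x$ occur, and each of them occurs in at most $\# B_{h \varphi}(2P, 2\delta)$ pairs. Hence
\[
P^{-N} \# B_h(P, \delta) \ll P^{-N'} \# B_{h \varphi}(P, \delta).
\]
We apply this to each of the first $d - 1$ arguments in turn, keeping the others fixed. A substitution in the last argument replaces $P^{-1}$ by $O(P^{-1})$ in the defining inequalities, which is harmless by~\eqref{doubling}.

(3) Let $w$ and $w'$ be independent and uniform in $(\bbZ \cap [0, P/8])^{N_d}$. If $y = (y^1, \ldots, y^{d-1})$ satisfies the inequalities defining $\rho(\alpha \cdot H)$, then $|\mathbb{E}_w \, e(\alpha \cdot H(y, w))| \gg 1$. Therefore
\[
\rho(\alpha \cdot H) \ll \mathbb{E}_{y, w, w'} \, e(\alpha \cdot H(y, w - w')).
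\]
Integrate over $\alpha$, and note that $w - w'$ takes each value with probability $O(P^{-N_d})$.
\end{proof}

\subsection{} \label{circle}
Let $F \colon \bbZ^N \to \bbZ^R$ be given by ordinary integral forms of degree $d$. Its \emph{polarization} $G(y^1, \ldots, y^d)$ is the coefficient of $\tau_1 \cdots \tau_d$ in $F(\sum \tau_j y^j)$. Fix a box $\frakB \subset \bbR^N$, that is, a product of bounded intervals of positive length. For $\xi \in (\bbQ/\bbZ)^R$ of order $q$ and $\beta \in \bbR^R$ put
\[
S(\xi) = q^{-N} \sum_{x \bmod q} e(\xi \cdot F(x)), \qquad
I(\beta) = \int_{\frakB} e(\beta \cdot F(x)) \, dx,
\]
and define
\[
\frakS(\nu) = \sum_{\xi} S(\xi) \, e(-\xi \cdot \nu), \qquad
\frakJ(\mu) = \int_{\bbR^R} I(\beta) \, e(-\beta \cdot \mu) \, d\beta.
\]

\begin{prop}
Assume that the values of $G$ span $\bbQ^R$ and that
\begin{equation} \label{mean}
\int_{[0,1]^R} \rho(\alpha \cdot G)^{2^{-d}} \, d\alpha \ll P^{-dR + \eps}.
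\end{equation}
Then $\frakS$ and $\frakJ$ converge absolutely. For some $\delta > 0$, uniformly in $\nu \in \bbZ^R$, the number of $x \in \bbZ^N \cap P \frakB$ with $F(x) = \nu$ equals
\[
\frakS(\nu) \, \frakJ(P^{-d} \nu) \, P^{N - dR} + O(P^{N - dR - \delta}).
\]
Non-singular local solutions imply positivity of $\frakS$ and $\frakJ$, as in Main Theorem.
\end{prop}

\begin{proof}
Put $S_P(\alpha) = P^{-N} \sum_{x \in \bbZ^N \cap P \frakB} e(\alpha \cdot F(x))$. We use two standard facts, valid for arbitrary forms. The first is Weyl's differencing inequality~\cite[Section~2]{Bir62}:
\begin{equation} \label{weyl}
|S_P(\alpha)|^{2^{d-1}} \ll P^{\eps} \rho(\alpha \cdot G).
\end{equation}
For the second, let $h(\xi, \beta)$ be the maximum of $|\beta|$ and the order of $\xi$. If $h(\xi, \beta) \leq P$, then summation over residue classes~\cite[Section~5]{Bir62} gives
\begin{equation} \label{major}
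S_P(\xi + P^{-d} \beta) = S(\xi) I(\beta) + O(h(\xi, \beta)^2 P^{-1}).
\end{equation}
From~\eqref{mean} and~\eqref{weyl} we get
\begin{equation} \label{half}
\int_{[0,1]^R} |S_P(\alpha)|^{1/2} \, d\alpha \ll P^{-dR + \eps}.
\end{equation}

Let $\frakM(Q) \subset (\bbR/\bbZ)^R$ consist of the points $\xi + P^{-d} \beta$ with $h(\xi, \beta) \leq Q$, and put $\eta = 1/(2^{d+1} R)$. We claim that, for fixed $0 < \Delta < 1$,
\begin{equation} \label{minor}
S_P(\alpha) \ll P^{-\eta \Delta} \quad \text{if } \alpha \notin \frakM(P^{\Delta}).
\end{equation}
Choose linearly independent values $v_1, \ldots, v_R$ of $G$. Put $\gamma_k = \alpha \cdot v_k$ and $\theta = \Delta/(2R)$. By Dirichlet's theorem there are reduced fractions $a_k/q_k$ with $q_k \leq P^{d - \theta}$ and $|q_k \gamma_k - a_k| \leq P^{\theta - d}$. The map $z^1 \cdots z^d v_k$ of scalar arguments is a restriction of $G$. By Lemma~\ref{density}(2) and the divisor bound,
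\begin{align*}
\rho(\alpha \cdot G)
& \ll P^{-1} + P^{1 - d + \eps} \, \# \{ 1 \leq u \leq P^{d-1} \mid \| u \gamma_k \| \leq P^{-1} \} \\
& \ll P^{\eps} (P^{-1} + q_k^{-1} + q_k P^{-d}),
\end{align*}
because any $q_k$ consecutive integers contain $O(1 + q_k/P)$ such numbers $u$. If some $q_k$ exceeds $P^{\theta}$, the bound in~\eqref{minor} follows from~\eqref{weyl}. Otherwise $q = |\det(v_1, \ldots, v_R)| \, q_1 \cdots q_R$ satisfies $q \ll P^{\Delta/2}$ and $\|q \alpha\| \ll P^{\Delta/2 - d}$, so $\alpha \in \frakM(P^\Delta)$ for large $P$. This proves the claim.

Now let $h = h(\xi, \beta)$ be large and take $P = h^4$. Distinct points of $(\bbQ/\bbZ)^R$ of order at most $h$ are at distance at least $h^{-2}$, hence $\xi + P^{-d} \beta \notin \frakM(h^{1/2})$. So~\eqref{major} and~\eqref{minor} give
\begin{equation} \label{decay}
S(\xi) I(\beta) \ll h(\xi, \beta)^{-\eta/2}.
\end{equation}

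Next take $Q = P^{1/(4R + 4)}$. For large $P$ the arcs forming $\frakM(Q)$ are disjoint, and their total measure is $O(Q^{2R+1} P^{-dR})$. In the next two formulas we integrate over $(\bbQ/\bbZ)^R \times \bbR^R$, with the counting measure on the first factor. By~\eqref{major} and~\eqref{half},
\[
\int_{h \leq Q} |S(\xi) I(\beta)|^{1/2} \ll Q^{\eps} + Q^{2R+2} P^{-1/2} \ll Q^{\eps}.
\]
This holds for all large $Q$. Together with~\eqref{decay} and a dyadic decomposition, it yields
\[
\int_{h > Q} |S(\xi) I(\beta)| \ll Q^{-\eta/8}.
\]
Since $S(0) = 1$ and $I$ is continuous with $I(0) > 0$, both $\frakS$ and $\frakJ$ converge absolutely.

The number of solutions is $P^N \int S_P(\alpha) e(-\alpha \cdot \nu) \, d\alpha$. By~\eqref{half} and~\eqref{minor}, the complement of $\frakM(Q)$ contributes $O(P^{N - dR + \eps} Q^{-\eta/2})$. By~\eqref{major} and the last estimate, $\frakM(Q)$ contributes
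\[
P^{N - dR} \bigl( \frakS(\nu) \frakJ(P^{-d} \nu) + O(Q^{-\eta/8} + Q^{2R+3} P^{-1}) \bigr).
\]
This proves the asymptotic formula.

As $I$ is integrable, $\frakJ$ is the continuous density of the image under $F$ of the Lebesgue measure on $\frakB$. By the implicit function theorem it is positive at the image of a non-singular interior point. Finally, $\frakS(\nu) = \prod_p \frakS_p(\nu)$, where
\[
\frakS_p(\nu) = \lim_{k \to \infty} p^{k(R - N)} \, \# \{ x \bmod p^k \mid F(x) \equiv \nu \bmod p^k \},
\]
and $\sum_p |\frakS_p(\nu) - 1|$ converges uniformly in $\nu$. By Hensel's lemma, a non-singular solution over $\bbZ_p$ gives $\frakS_p(\nu) > 0$.
\end{proof}

\section{Preliminaries on families of multilinear forms}
\label{sect_forms}

We need a version over $\bbQ$ of Schmidt's regularization~\cite{Sch} and of the universality of forms of high rank (compare~\cite{KazZie}). We include the proofs.

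\subsection{} \label{dense}
For $\varnothing \neq S \subset [d]$, a \emph{form with support $S$} is a $\bbQ$-valued multilinear function of vectors $u_j \in \bbQ^m$, $j \in S$. Let $\calG = (g_c)_{c \in [w]}$ be a family of forms with supports $S_c$. A \emph{tiling} of $S$ is a subset $\mu \subset [w]$ such that the sets $S_c$, $c \in \mu$, form a partition of $S$. We put $g_\mu = \prod_{c \in \mu} g_c$. A form with support $S$ is \emph{generated} by $\calG$ if it is a linear combination of the $g_\mu$ for tilings $\mu$ of $S$.

Vectors $u_{j,i} \in \bbQ^m$, $j \in [d]$, $i \in [k]$, determine a \emph{table} of size $k$, with the entries
\[
x_{c, \iota} = g_c \bigl( (u_{j, \iota_j})_{j \in S_c} \bigr), \qquad c \in [w], \ \iota \in [k]^{S_c}.
\]
We call $\calG$ \emph{$k$-dense} if these tables are Zariski dense in the space of all rational arrays $(x_{c, \iota})$. We call it \emph{$k$-universal} if every such array is a table.

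\begin{lemm}
Let $K = k + w k^{d-1}$. If $\calG$ is $K$-dense, then it is $k$-universal.
\end{lemm}

\begin{proof}
Fix a rational array $y$ of size $k$. Regard an array $x$ of size $K$ with indeterminate entries as a family of multilinear forms $x_c$ on a space with basis $e_1, \ldots, e_K$. For $j \in [d]$ let $M_j \leq w k^{d-1}$ be the number of pairs $(c, \iota)$ with $\max S_c = j$ and $\iota \in [k]^{S_c \setminus \{j\}}$. We construct vectors
\[
v_{j,i} = e_i + \sum_{l \in [M_j]} \lambda_{j,i,l} \, e_{k+l}, \qquad i \in [k],
\]
on which the family $x$ has the table $y$. The construction is by induction on $j$, and $\lambda_{j,i,l}$ will be a rational function of the entries of the $x_c$ with $\max S_c \leq j$.

For fixed $j$ and $i$, the conditions coming from the $x_c$ with $\max S_c = j$ form a square linear system in the $\lambda_{j,i,l}$. Its matrix has the entries
\[
x_c \bigl( (v_{j', \iota_{j'}})_{j' \in S_c \setminus \{j\}}, \, e_{k+l} \bigr).
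\]
For each $j' < j$ the vectors $v_{j',1}, \ldots, v_{j',k}$ are linearly independent. Hence these entries are linearly independent linear forms in the new indeterminates, over the field generated by the old ones. So the determinant is non-zero and the system can be solved.

By density, all the $\lambda_{j,i,l}$ are defined at the table of some vectors $u_{j,i}$, $i \in [K]$. Specialize $x$ to this table and replace each $e_l$ in $v_{j,i}$ by $u_{j,l}$. On the resulting vectors $\calG$ has the table $y$.
\end{proof}

\subsection{} \label{notdense}
The next argument is that of Bik, Draisma and Eggermont~\cite{BDE}.

\begin{lemm}
If $\calG$ is not $K$-dense, then some $g_c$ is generated by the other members of $\calG$ and at most $w (K+1)^d$ forms whose supports are proper subsets of $S_c$.
\end{lemm}

\begin{proof}
Let $\Phi \neq 0$ be a polynomial of minimal degree vanishing on all tables of size $K$. Among the variables occurring in $\Phi$ choose $x_{c, \iota}$ with $S = S_c$ of maximal cardinality. By minimality, $\partial \Phi / \partial x_{c, \iota}$ does not vanish at the table $x^0$ of some vectors $u_{j,i}$.

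For $j \in S$ replace $u_{j, \iota_j}$ by $u_{j, \iota_j} + \tau_j v_j$. Each entry of the table becomes a polynomial in the $\tau_j$, of degree at most one in each of them. For $\varnothing \neq J \subset S$, its coefficient at $\prod_{j \in J} \tau_j$ is zero or a form in the $v_j$ with support $J$. Such a form arises from a member of $\calG$ by fixing some arguments at vectors $u_{j,i}$, so there are at most $w (K+1)^d$ of them.

Evaluate $\Phi$ at the new table and take the coefficient of $\prod_{j \in S} \tau_j$, which must vanish. By the maximality of $S$, we find that
\[
\sum_{c' \colon S_{c'} = S} \frac{\partial \Phi}{\partial x_{c', \iota}}(x^0) \, g_{c'}
\]
is generated by those of the above forms which have $J \neq S$. The coefficient of $g_c$ in this sum is non-zero.
\end{proof}

\subsection{} \label{regular}
Iterating the last step gives the regularization we need.

\begin{coro}
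For each $k$ there is $B = B(d, r, k)$ such that any $r$ forms with support $[d]$ are generated by a $k$-universal family with at most $B$ members.
\end{coro}

\begin{proof}
Start with the given forms. As long as the current family is not $k$-universal, Lemmas~\ref{dense} and~\ref{notdense} allow us to replace one member by forms with smaller supports. The new family still generates the given forms.

Let $w_j$ be the number of members whose support has $j$ elements. Each step decreases $(w_d, \ldots, w_1)$ lexicographically. The new vector lies in a finite set determined by $d$, $k$ and the old vector. Induction along the lexicographic well-ordering therefore bounds the size of the final family in terms of $d$, $k$ and the initial vector $(r, 0, \ldots, 0)$.
\end{proof}

\section{Proof of the main result}
\label{sect_proof}

We identify a noncommutative form $\sum f_{i_1 \ldots i_d} \, x_{i_1} \cdots x_{i_d}$ with the multilinear map
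\[
(X^1, \ldots, X^d) \mapsto \sum f_{i_1 \ldots i_d} \, X^1_{i_1} \cdots X^d_{i_d},
\]
whose arguments are $m$-tuples of numbers or of matrices. The polarization of $f \colon M_n(\bbZ)^m \to \Lambda$ is then
\[
G(X^1, \ldots, X^d) = \sum_{\pi} f(X^{\pi(1)}, \ldots, X^{\pi(d)}),
\]
where $\pi$ runs through the permutations of $[d]$. Since $\Lambda$ is a direct summand of $M_n(\bbZ)^r$, a choice of its basis turns $f$ into $R$ ordinary integral forms. It suffices to verify the assumptions of Proposition~\ref{circle} for $G$.

\subsection{} \label{colour}
We begin with a combinatorial fact. It plays the role of the extraction of a diagonal tensor from a graph tensor, for which see~\cite{VraChr}. Call a sequence $(i_1, \ldots, i_d)$ \emph{tangled} if none of the non-empty level sets of $j \mapsto i_j$ is an interval in $[d]$.

\begin{lemm}
For every positive integer $C$ there exist $t$ and maps $\chi_1, \ldots, \chi_{d-1} \colon [C t^2] \to [t]$ such that no tangled sequence satisfies $\chi_j(i_j) = \chi_j(i_{j+1})$ for all $j \in [d-1]$.
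\end{lemm}

\begin{proof}
Put $t = d^d (2C)^d$. Choose maps $\chi_j \colon [2 C t^2] \to [t]$ independently and uniformly at random.

In a tangled sequence with $k$ distinct values, each value fills at least two maximal constant runs. So $i_j \neq i_{j+1}$ for at least $2k - 1$ indices $j$, and the sequence satisfies the equalities with probability at most $t^{1 - 2k}$. There are at most $d^d$ partitions of $[d]$, and a partition with $k$ parts comes from at most $(2 C t^2)^k$ sequences. Hence the expected number of tangled sequences satisfying the equalities is at most $d^d (2C)^d t = t^2$.

Fix maps for which this bound holds, and delete from $[2 C t^2]$ one term of each such sequence. At least $C t^2$ elements remain.
\end{proof}

\subsection{} \label{diagonal}
The assumption on the strength enters only through the following statement.

\begin{prop}
For every positive integer $C$ there exist $t$ and $\sigma$, depending only on $d$, $r$ and $C$, with the following property. Put $s = C t^2$ and $\Omega = [r] \times [s]$. If $f$ has strength greater than $\sigma$, then there are maps $p_1, \ldots, p_{d-1} \colon \Omega \to [t]$, vectors $u_{j, \omega} \in \bbZ^m$ for $j \in [d]$ and $\omega \in \Omega$, and linearly independent $\lambda_1, \ldots, \lambda_r \in \bbZ^r$, such that
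\[
f(u_{1, \omega_1}, \ldots, u_{d, \omega_d}) =
\begin{cases}
\lambda_l & \text{if } \omega_1 = \cdots = \omega_d \in \{l\} \times [s], \\
0 & \text{if the $\omega_j$ are not all equal},
\end{cases}
\]
whenever $p_j(\omega_j) = p_j(\omega_{j+1})$ for all $j \in [d-1]$.
\end{prop}

\begin{proof}
Lemma~\ref{colour}, applied to $C r^2$, gives $t_0$ and maps $\chi_j \colon [C r^2 t_0^2] \to [t_0]$. Put $t = r t_0$, so that $s = C r^2 t_0^2$. Identify $[t]$ with $[r] \times [t_0]$ and let $p_j(l, i) = (l, \chi_j(i))$. Put $\sigma = 2^B$, where $B = B(d, r, rs)$.

By Corollary~\ref{regular} we can write $f = \sum_\mu \lambda_\mu g_\mu$ for an $rs$-universal family $(g_c)$ with at most $B$ members. Here $\lambda_\mu \in \bbQ^r$, and $\mu$ runs through the tilings of $[d]$, of which there are at most $\sigma$.

Call $\mu$ \emph{split} if some non-empty proper interval $J \subset [d]$ is a union of supports $S_c$ with $c \in \mu$. In this case $g_\mu$ is the product of a form with support $J$ and a form with the complementary support. As $J$ is an interval, $g_\mu$ lies in the two-sided ideal generated by one noncommutative form of degree $\# J$. So every linear combination of the $g_\mu$ with $\mu$ split has strength at most $\sigma$. Consequently, the vectors $\lambda_\mu$ with $\mu$ non-split span $\bbQ^r$. Choose non-split tilings $\mu_1, \ldots, \mu_r$ for which the vectors $\lambda_l = \lambda_{\mu_l}$ are linearly independent.

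By universality there are $u_{j, \omega} \in \bbQ^m$ with the following property. The number $g_c((u_{j, \omega_j})_{j \in S_c})$ equals $1$ if all $\omega_j$, $j \in S_c$, are equal to one pair $(l, i)$ with $c \in \mu_l$, and it equals $0$ otherwise.

Assume that $p_j(\omega_j) = p_j(\omega_{j+1})$ for all $j$. Then $\omega_j = (l, i_j)$ with $l$ independent of $j$, and $\chi_j(i_j) = \chi_j(i_{j+1})$. If $g_\mu(u_{1, \omega_1}, \ldots, u_{d, \omega_d}) \neq 0$, then $\mu \subset \mu_l$, hence $\mu = \mu_l$. Moreover, the level sets of $j \mapsto i_j$ are then unions of supports $S_c$, $c \in \mu_l$. Since $\mu_l$ is not split, the sequence $(i_j)$ is constant or tangled, and the latter is excluded by the choice of the $\chi_j$. For a constant sequence $g_{\mu_l}$ takes the value $1$.

This proves the formula over $\bbQ$. Multiplying all the $u_{j, \omega}$ by one positive integer clears the denominators.
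\end{proof}

\subsection{} \label{bilinear}
Next we count factorizations of an integer matrix. For a subspace $L \subset \bbQ^b$ let $\det L$ be the covolume of the lattice $L \cap \bbZ^b$. Recall that $\det L = \det L^\perp$. We use the following case of Godement's convergence criterion for Eisenstein series (see~\cite[Section~2]{FMT} and~\cite[II.1.5]{MoeWal}). If $0 < k_1 < k_2 < b$, then
\begin{equation} \label{godement}
\sum (\det L_1)^{-s_1} (\det L_2)^{-s_2} < \infty \quad \text{for } s_1 > k_2, \ s_2 > b - k_1,
\end{equation}
where the sum is over the flags $L_1 \subset L_2 \subset \bbQ^b$ with $\dim L_1 = k_1$ and $\dim L_2 = k_2$.

\begin{lemm}
Let $a'$, $a''$, $k$ and $b$ be positive integers such that $b > (k+1) \max(a', a'')$, and let $c \geq 1$. Uniformly in $A$, the number of pairs of integer matrices $Y$ of size $a' \times b$ and $Z$ of size $b \times a''$ with $|Y| \leq P$, $|Z| \leq c P^k$ and $YZ = A$ is
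\[
\ll P^{b (a' + k a'') - (k+1) a' a'' + \eps}.
\]
\end{lemm}

\begin{proof}
By subtracting solutions with the same $Y$, and doubling $c$, we may assume that $A = 0$. Put
\[
\psi(i, j) = i (b - j) + k j (b - i).
\]
By the assumption on $b$, this function is increasing in each variable for $0 \leq i \leq a'$ and $0 \leq j \leq a''$. The required bound is $P^{\psi(a', a'') + \eps}$. The pairs with $Y = 0$ or $Z = 0$ contribute $O(P^{\psi(0, a'')} + P^{\psi(a', 0)})$.

Now let the rows of $Y$ span a space $L$ of dimension $i \geq 1$, and let the columns of $Z$ span a space $L'$ of dimension $j \geq 1$. Then $L \subset L'^\perp$ and $i < b - j$. The lattice $L \cap \bbZ^b$ contains $i$ independent vectors of length $O(P)$. Hence $P^i / \det L \gg 1$, and this lattice has $O(P^i / \det L)$ vectors of length $O(P)$. Since $a' \leq b - j$, the number of matrices $Y$ with given $L$ is
\[
\ll (P^i / \det L)^{a'} \ll (P^i / \det L)^{b - j + \eps}.
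\]
In the same way, the number of $Z$ with given $L'$ is $\ll (P^{kj} / \det L')^{b - i + \eps}$. Summing over the flags $L \subset L'^\perp$ by~\eqref{godement}, we obtain $O(P^{\psi(i, j) + (i + kj) \eps})$ pairs.
\end{proof}

\subsection{} \label{spread}
Let $H$ be a multilinear map with values in a lattice, and let $V$ be a subspace of the rational span of this lattice. We say that $H$ is \emph{spread over $V$} if its values span $V$ and
\[
\Prob(H = v) \ll P^{-d \dim V + \eps} \quad \text{uniformly in } v.
\]

\begin{lemm}
\mbox{}
\begin{enumerate}
\item If $H$ and $H'$ have the same target and are spread over $V$ and $V'$, then $H \oplus H'$ is spread over $V + V'$.
\item Let $b_0, b_d \in [a]$, and let $b_j = (d+1)^j a$ for $j \in [d-1]$. Then the product $Y^1 \cdots Y^d$ of integer matrices $Y^j$ of sizes $b_{j-1} \times b_j$ is spread over the space of all $b_0 \times b_d$ matrices.
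\end{enumerate}
\end{lemm}

\begin{proof}
(1) The pairs in $V \times V'$ with a given sum lie in an affine space of dimension $\dim (V \cap V')$. It contains $O(P^{d \dim (V \cap V')})$ lattice points of size $O(P^d)$. Multiply this by the bounds for the two probabilities.

(2) Every matrix unit is such a product. Put $Z_j = Y^j \cdots Y^d$, so that $|Z_j| \ll P^{d - j + 1}$. We show by descending induction that, uniformly in $A$,
\[
\Prob(Z_j = A) \ll P^{-(d - j + 1) b_{j-1} b_d + \eps}.
\]
This is clear for $j = d$. Let $j < d$ and $k = d - j$. By induction, each value of the pair $(Y^j, Z_{j+1})$ has probability $\ll P^{-b_j (b_{j-1} + k b_d) + \eps}$. Since $b_j > (k+1) \max(b_{j-1}, b_d)$, Lemma~\ref{bilinear} bounds the number of values with product $A$, and the claim follows.
\end{proof}

\subsection{} \label{traceless}
We now fix the constants. Put
\[
D = (d+1)^d, \qquad K = 2^{d+1}, \qquad C = 20 K D^2.
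\]
Let $t$, $s$ and $\sigma$ be given by Proposition~\ref{diagonal} for this $C$, and let $n_0 = \max(t D, K r d^2)$. In the rest of this section $f$ has strength greater than $\sigma$, and $n \geq n_0$.

\begin{lemm}
There are multilinear maps $H_1, \ldots, H_L$, with $L \leq s / K$, such that $H_i^{\oplus s} \leq G$ for each $i$, and $H_1 \oplus \cdots \oplus H_L$ is spread over $\fsl_n(\bbQ)^r$.
\end{lemm}

\begin{proof}
Put $a = \lfloor n / (t D) \rfloor$, so that $a \geq n / (2 t D)$. For disjoint non-empty sets $I, J \subset [n]$ let $M_{I,J}$ be the space of rational matrices supported on $I \times J$. By a \emph{corner} we mean a space $g M_{I,J} g^{-1}$ with $g \in \mathrm{GL}_n(\bbZ)$ and $\# I, \# J \leq a$.

We first construct, for each corner $U$, a map $H$ which is spread over $U^r$ and satisfies $H^{\oplus s} \leq G$. Since $G$ commutes with conjugation, we may assume that $U = M_{I,J}$. Put $b_0 = \# I$, $b_d = \# J$, and $b_j = (d+1)^j a$ for $j \in [d-1]$. We have
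\[
2a + t (b_1 + \cdots + b_{d-1}) \leq t D a \leq n.
\]
So there are pairwise disjoint sets $I_{j,p} \subset [n] \setminus (I \cup J)$ with $\# I_{j,p} = b_j$, for $j \in [d-1]$ and $p \in [t]$. For $\omega \in \Omega$ put $I_0(\omega) = I$, $I_d(\omega) = J$, and $I_j(\omega) = I_{j, p_j(\omega)}$ for $j \in [d-1]$.

Let $Y^j_\omega$ be a variable integer matrix supported on $I_{j-1}(\omega) \times I_j(\omega)$, and substitute
\[
X^j = \sum_{\omega \in \Omega} u_{j, \omega} \otimes Y^j_\omega \in \bbZ^m \otimes M_n(\bbZ).
\]
The product $Y^j_\omega Y^{j'}_{\omega'}$ vanishes unless $j' = j + 1$ and $p_j(\omega) = p_j(\omega')$. Thus only the identity permutation contributes to $G$, and Proposition~\ref{diagonal} gives
\[
G(X^1, \ldots, X^d) = \sum_{i \in [s]} \sum_{l \in [r]} \lambda_l \otimes Y^1_{(l,i)} \cdots Y^d_{(l,i)}.
\]
This is $H^{\oplus s}$, where $H = \sum_l \lambda_l \otimes Y^1_l \cdots Y^d_l$, the matrix $Y^j_l$ has size $b_{j-1} \times b_j$, and the products are placed in the block $I \times J$. By Lemma~\ref{spread}, $H$ is spread over $\sum_l \lambda_l \otimes U = U^r$.

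By Lemma~\ref{spread}(1), it remains to write $\fsl_n(\bbQ)$ as a sum of at most $s / K = 5 (2 t D)^2$ corners. For a non-zero proper subspace $W \subset \bbQ^n$, let $\mathfrak{n}(W)$ be the space of matrices which vanish on $W$ and have image in $W$. A basis of $W \cap \bbZ^n$ extends to a basis of $\bbZ^n$, so $\mathfrak{n}(W)$ is conjugate under $\mathrm{GL}_n(\bbZ)$ to some $M_{I, [n] \setminus I}$. Hence it is a sum of at most $(2 t D)^2$ corners. Its annihilator under the trace form is the stabilizer of $W$. So it suffices to find five subspaces whose common stabilizer consists of the scalars.

Take $W_0 = \bbQ e_1$. Let $W_1$ and $W_2$ be spanned by the $e_i$ with $i$ odd and even, respectively. Let $W_3$ and $W_4$ be spanned by the $e_i + e_{i+1}$ with $i < n$ odd and even, respectively. For $i < n$ the line $\bbQ e_{i+1}$ equals $(\bbQ e_i + W_3) \cap W_2$ if $i$ is odd, and $(\bbQ e_i + W_4) \cap W_1$ if $i$ is even. A matrix preserving all five subspaces is therefore diagonal. Since it preserves $W_3$ and $W_4$, its consecutive diagonal entries are equal.
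\end{proof}

\subsection{} \label{traces}
The remaining $r' = r - \dim \calC$ equations concern the traces.

\begin{lemm}
There are multilinear maps $H'_1, \ldots, H'_K$ such that $H'_1 \oplus \cdots \oplus H'_K \leq G$ and, for each $\kappa \in [K]$, the values of $\tr H'_\kappa$ span $\calC^\perp$ and
\[
\Prob(\tr H'_\kappa = 0) \ll P^{-d r' + \eps}.
\]
\end{lemm}

\begin{proof}
For $u = (u_1, \ldots, u_d) \in (\bbZ^m)^d$ let $\tau(u) \in \bbZ^r$ be the sum of the values of $f$ at the $d$ cyclic shifts of $u$. A noncommutative form is a sum of commutators if and only if the sum of its cyclic shifts is zero. Hence the vectors $\tau(u)$ span $\calC^\perp$. Choose $u^{(1)}, \ldots, u^{(r')}$ for which they form a basis.

Let $i_1, \ldots, i_d \in [n]$ be distinct, put $i_0 = i_d$, and let $X^j = z^j u_j \otimes E_{i_{j-1}, i_j}$. Here the $z^j$ are integer variables and $E_{i,i'}$ is a matrix unit. Only the cyclic shifts contribute to $G(X^1, \ldots, X^d)$, and its trace is $z^1 \cdots z^d \, \tau(u)$. Adding such substitutions on disjoint sets of indices gives the direct sum of the resulting maps.

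Since $n \geq K r' d^2$, we can do this on $K r' d$ disjoint sets. Divide them into $K$ groups, and use each $u^{(l)}$ exactly $d$ times in each group. We obtain $H'_1 \oplus \cdots \oplus H'_K \leq G$ with
\[
\tr H'_\kappa = \sum_{l \in [r']} \Bigl( \sum_{i \in [d]} z^1_{l,i} \cdots z^d_{l,i} \Bigr) \tau(u^{(l)}).
\]
This vanishes only if all the inner sums vanish, and these events are independent. For one inner sum, the probability that all $d$ products are zero is $O(P^{-d})$. The probability that a given product is non-zero and equals minus the sum of the others is $O(P^{-d + \eps})$, by the divisor bound.
\end{proof}

\subsection{}
We can now combine the two families of restrictions.

\begin{proof}[Proof of Main Theorem]
By Lemmas~\ref{traceless} and~\ref{traces}, the values of $G$ span $\Lambda \otimes \bbQ$. Lemma~\ref{density} gives
\[
\rho(\alpha \cdot G) \ll \rho(\alpha \cdot H_i)^s \ \text{ for } i \in [L],
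\qquad
\rho(\alpha \cdot G) \ll \prod_{\kappa \in [K]} \rho(\alpha \cdot H'_\kappa).
\]
Put $H = H_1 \oplus \cdots \oplus H_L$. Since $\rho \leq 1$ and $L/s + 1/K \leq 2^{-d}$, it follows that
\begin{align*}
\rho(\alpha \cdot G)^{2^{-d}}
& \ll \prod_{i \in [L]} \rho(\alpha \cdot H_i) \cdot \max_{\kappa \in [K]} \rho(\alpha \cdot H'_\kappa) \\
& \leq \sum_{\kappa \in [K]} \rho(\alpha \cdot (H \oplus H'_\kappa)).
\end{align*}
The values of $H$ are traceless. Therefore
\begin{align*}
\Prob(H \oplus H'_\kappa = 0)
& \leq \Prob(\tr H'_\kappa = 0) \cdot \max_v \Prob(H = v) \\
& \ll P^{-d r' - d r (n^2 - 1) + \eps} = P^{-dR + \eps}.
\end{align*}
Now Lemma~\ref{density}(3) yields~\eqref{mean}, and Proposition~\ref{circle} applies.
\end{proof}

\section{Applications to Waring's problem and module varieties}
\label{sect_appl}

\subsection{} \label{nonsingular}
For a noncommutative form $f$ let $\bar f \in \bbQ[x_1, \ldots, x_m]$ be its commutative image. The following is the counterpart for matrix rings of the theorems of Birch and Skinner on a non-singular form.

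\begin{theo}
There exists $m_0$, depending only on $d$, with the following property. If $f$ is an integral noncommutative form of degree $d$ in $m \geq m_0$ variables and $\bar f$ is non-singular, then the conclusions of Main Theorem hold for every $n \geq 1$, with $\Lambda = M_n(\bbZ)$ and $R = n^2$.
\end{theo}

\begin{proof}
As $\bar f \neq 0$, the form $f$ is not a sum of commutators. If $f$ has strength $k$, then $\bar f = \sum_{i \in [k]} g_i h_i$ with forms $g_i$, $h_i$ of positive degree. Their common zeros are singular points of $\bar f$, so $2k \geq m$. Thus Main Theorem applies if $m > 2 \sigma$ and $n \geq n_0$.

For $n < n_0$ we use Birch's theorem~\cite{Bir62}. It gives the same conclusions provided the locus $V^*$, on which the differential has rank less than $R$, has codimension greater than $R (R+1) (d-1) 2^{d-1}$.

Let $0 \neq B \in M_n(\bbC)$. Idempotents span $M_n(\bbC)$, so there is an idempotent $E$ with $\tr(BE) \neq 0$. On the $m$-dimensional space of tuples $(x_1 E, \ldots, x_m E)$ the function $\tr(B f(X))$ equals $\tr(BE) \bar f(x)$. Hence its cone of critical points meets this space only in $0$, and has codimension at least $m$. The locus $V^*$ is the union of these cones, so it has codimension at least $m - n^2 + 1$. Birch's condition therefore holds for all $n < n_0$ once $m$ is large in terms of $d$.
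\end{proof}

\subsection{}
Richman~\cite{Ric} proved that for $n \geq d$ every matrix in $M_n(\bbZ)$ is a sum of seven $d$th powers. We use this to remove the local conditions in Waring's problem.

\begin{coro}
Let $m \geq \max(m_0, 8)$ and $n \geq d$. There is $c > 0$ such that, for all large $P$ and all $A \in M_n(\bbZ)$ with $|A| \leq c P^d$, the number of solutions of
\[
X_1^d + \cdots + X_m^d = A, \qquad X_i \in M_n(\bbZ), \ |X_i| \leq P,
\]
equals $\frakS(A) \frakJ(P^{-d} A) P^{(m - d) n^2} (1 + O(P^{-\delta}))$. Moreover,
\[
1 \ll \frakS(A) \frakJ(P^{-d} A) \ll 1.
\]
\end{coro}

\begin{proof}
By Theorem~\ref{nonsingular}, only the lower bound needs a proof. For each $A$, Richman's theorem gives an integral solution in which $X_1$ is the identity matrix. Such a solution is non-singular. Taking $A = 0$ and rescaling, we get $\frakJ(0) > 0$. By continuity $\frakJ \gg 1$ near $0$.

For a prime $p$ there is $k$, depending only on $p$ and $d$, such that every matrix over $\bbZ_p$ congruent to the identity modulo $p^k$ is a $d$th power. So we may vary $X_2, \ldots, X_m$ freely in their classes modulo $p^k$ and still solve for $X_1$. This shows that $\frakS_p(A) \geq p^{-k (m-1) n^2}$. The Euler product converges uniformly in $A$, hence $\frakS(A) \gg 1$.
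\end{proof}

For a sum of at least $C$ powers, the conclusion of Proposition~\ref{diagonal} holds with $t = 1$ and standard basis vectors, so no regularization is needed. Thus, for $n \geq \max((d+1)^d, 2^{d+1} d^2)$, the corollary holds for all $m \geq 40 \cdot 2^d (d+1)^{2d}$.

\subsection{}
The zero scheme of $f$ on $M_n(\bbC)^m$ is the scheme of $n$-dimensional modules over $\bbC\langle x_1, \ldots, x_m \rangle / (f_1, \ldots, f_r)$. Algebras for which such schemes have the expected dimension were studied by Etingof and Ginzburg~\cite{EtiGin} under the name of representation complete intersections. Glazer and Hendel~\cite{GlaHen} proved flatness and rationality of singularities, uniformly in $n$, for sums of many word maps in disjoint sets of variables. The next result needs no separation of variables. It is an analogue, uniform in $n$, of the theorem of Ananyan and Hochster~\cite{AnaHoc} that commutative forms of large strength are a regular sequence.

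\begin{theo}
Under the assumptions of Main Theorem, the morphism $f \colon M_n(\bbC)^m \to \Lambda \otimes \bbC$ is flat, and its fibres are reduced with rational singularities. In particular, the coordinate ring of $M_n(\bbC)^m$ is free over the subalgebra generated by the entries of $f(X)$, and the scheme of $n$-dimensional modules is an irreducible normal complete intersection of dimension $m n^2 - R$.
\end{theo}

\begin{proof}
We use the following result of Cluckers, Glazer and Hendel~\cite[Theorem~A]{CGH}. Let $F \colon \mathbb{A}^N \to \mathbb{A}^R$ be a dominant polynomial map with integral coefficients. If the numbers
\[
p^{k(R - N)} \, \# \{ x \bmod p^k \mid F(x) \equiv \nu \bmod p^k \}
\]
are bounded independently of $p$, $k$ and $\nu$, then over $\bbQ$ the map $F$ is flat and has reduced fibres with rational singularities.

Our map is dominant, because the image of the Lebesgue measure on a box has a density. The above number equals $\sum_{p^k \xi = 0} S(\xi) e(-\xi \cdot \nu)$, so it is at most $\sum_\xi |S(\xi)| < \infty$. This proves the first assertion.

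A flat non-negatively graded module over a positively graded polynomial ring is free. The zero fibre has codimension $R$ and is defined by $R$ equations. It is normal and, being a cone, connected. Hence it is irreducible.
\end{proof}

\end{document}
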